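\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\GL}{{\bf GL}}
\newcommand{\SL}{{\bf SL}}
\newcommand{\cd}{{\rm cd}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The Jordan constant of the affine Cremona group]{On the Jordan constant of the affine Cremona group and finite automorphism groups of acyclic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that, for all large $n$, every finite group of polynomial automorphisms of complex affine $n$-space has an abelian normal subgroup of index at most $(n+1)!$. Thus the affine Cremona group has the same Jordan constant as the general linear group. The bound holds for every smooth acyclic variety, and the groups that come close to it are shown to have a fixed point.
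\end{abstract}

\maketitle

\section*{Introduction}

This paper is about finite groups of polynomial automorphisms. Following Popov \cite{Po1}, \cite{Po2}, a group $\mathcal G$ is called \emph{Jordan} if its finite subgroups have abelian normal subgroups of bounded index. The least bound $J_{\mathcal G}$ is its \emph{Jordan constant}. Collins \cite{Co} proved that $J_{\GL_n({\bf C})}=(n+1)!$ for $n\ge71$.

Popov observed in \cite[Sect.\,2]{Po1} that a finite subgroup of $\Aut({\bf A}^n)$ obeys the linear bound if it has a fixed point. He deduced this bound for $p$-groups and noted that the general case would follow from a positive solution of the fixed point problem. That $\Aut({\bf A}^n)$ is Jordan was later proved by Mundet i Riera \cite{Mu}, for all acyclic manifolds, and also follows from the theorems of Prokhorov--Shramov \cite{PS} and Birkar \cite{Bi}. These proofs do not determine the constant. We show that for large $n$ the linear bound holds with no assumption about fixed points.

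\begin{main}
There is an absolute constant $c$ with the following property. Let $X$ be a smooth complex variety of dimension $n$ with the integral homology of a point, and let $G$ be a finite subgroup of $\Aut(X)$. Then either $G$ has an abelian normal subgroup of index at most $c\cdot n!$, or $G$ has a fixed point and its quotient by the center is $\Alt_{n+1}$ or $\Sym_{n+1}$. In particular,
\[
J_{\Aut({\bf A}^n)}=(n+1)!\quad\text{for all sufficiently large }n .
\]
\end{main}

There is little room for error here. Monomial groups already require the index $n!$. Moreover, powers of the Heisenberg group of order $p^3$, extended by a suitable automorphism, show that one prime $p$ may contribute about $p^{2n/p}$ to the index. Estimating the primes separately therefore gives about $(n!)^2$, and different primes have to be compared with one another.

Section 1 contains the tools for this comparison. In Section 2 we obtain the bound up to an exponential factor, in a form that also applies to centralizers. In Section 3 we find large alternating subgroups, prove that they have fixed points, and apply that bound to their centralizer.

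The fixed point theory we start from is classical, cf.\ Oliver \cite{Ol}. Subgroups involving few primes were used for the Jordan property by Mundet i Riera and Turull \cite{MT}, \cite{Mu}. The analysis by components and normal subgroups of symplectic type is standard for linear groups, cf.\ \cite{Co}. Like \cite{Co} and \cite{Mu}, we use the classification of finite simple groups. We do not compute how large $n$ must be.

\subsection*{\it Conventions and notation}

Throughout, $X$ and $n$ are as in the theorem, and subgroups of $\Aut(X)$ are finite. Constants in $O(\cdot)$ are absolute unless a parameter has been fixed.

A \emph{constituent} of a module is an isomorphism class of its irreducible submodules. A \emph{component} of a group is a subnormal quasisimple subgroup. We write $E(H)$ for the product of the components of $H$, and $F(H)$ for its Fitting subgroup. The group $F^*(H)=F(H)E(H)$ contains its centralizer.

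A \emph{lift} of a section $U/U'$ is a minimal subgroup $H\subseteq U$ mapping onto it. The kernel then lies in the Frattini subgroup of $H$, so the preimage in $H$ of a nilpotent normal subgroup is nilpotent. We also use the following consequence of Maschke's theorem. Suppose that a $p'$-group acts on a $p$-group with an equivariant elementary abelian quotient $\bar B$. Then a minimal stable subgroup $B$ mapping onto $\bar B$ has Frattini quotient $\bar B$, and an element of the $p'$-group centralizing $\bar B$ centralizes $B$.

\section{Tangent representations}

\subsection{Fixed points}

\begin{definition}
A finite group $H$ is \emph{admissible} if it has a series $P\lhd H'\lhd H$ such that $P$ and $H/H'$ have prime power orders and $H'/P$ is cyclic.
\end{definition}

\begin{lemma}\label{smith}
Let $H\subset\Aut(X)$ be admissible. Then $X^P$ is nonempty and connected, $\chi(X^{H'})=1$, and $X^H\ne\varnothing$. A subgroup of $\Aut(X)$ acts faithfully on the tangent space at each of its fixed points.
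\end{lemma}

\begin{proof}
This is well known, cf.\ \cite{Ol}, \cite{Se}, \cite[Sect.\,2.2]{Po2}. If $P$ is a $p$-group, then $X^P$ is ${\bf F}_p$-acyclic by Smith theory. Its homology is finitely generated, so it is ${\bf Q}$-acyclic. The Lefschetz formula gives $\chi(X^{H'})=1$. If $H/H'$ is a $q$-group, then $\chi(X^H)\equiv1\bmod q$.
\end{proof}

So for a subgroup $P$ of prime power order, the tangent $P$-module does not depend on the fixed point. We denote it by $T_P$. It is faithful, compatible with restriction and conjugation, and \emph{may be computed at a fixed point of any admissible group containing $P$}. For an element $g$ of prime power order put $\cd(g)={\rm codim}\,X^g$.

\begin{definition}\label{width}
Let $k\ge1$. A group $\Gamma\subset\Aut(X)$ has \emph{width at most $k$} if the following holds for every subgroup $H=(P\rtimes\langle t\rangle)\times Q$ of $\Gamma$ in which the orders of $P,t,Q$ are powers (possibly trivial) of three distinct primes. At some fixed point, the tangent $H$-module is $T'\oplus T''$, where $T''$ is a sum of linear characters, $s$ of which are distinct, and
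\[
\dim T'+s\le k,\qquad (s-1)n^{3/4}\le k .
\]
\end{definition}

Every subgroup has width at most $n$: take $T''=0$.

\subsection{Chains of subgroups}

For a module $V$ put
\[
\delta(V)=\sum d,\qquad \nu(V)=\sum_{d>1}d,\qquad \sigma(V)=\sum(2d-1),
\]
where $d$ runs over the dimensions of the constituents, each constituent counted once. Thus $\sigma\le\delta+\nu\le2\delta$. We write $\delta(P)$ for $\delta(T_P)$, and so on. Since $d+d'-1\le dd'$, every $P\times Q$-module $V$ satisfies
\begin{equation}\label{pair}
\sigma(V|_P)+\sigma(V|_Q)\le2\delta(V).
\end{equation}

\begin{definition}
A \emph{step} is an inclusion $P\supset P'$ of index $p$ between $p$-subgroups of $\Aut(X)$. Its \emph{weight} is the largest dimension of a submodule $U\subseteq T_P$ such that $U\otimes\alpha\cong U$, where $\alpha$ is a nontrivial character of $P/P'$.
\end{definition}

\begin{lemma}\label{move}
Let a $p$-group $P$ normalize a group $R$ of prime power order.
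\begin{enumerate}
\item[\rm(i)] A step $P\supset P'$ has positive weight if $P'$ contains the stabilizer of a constituent of $T_R$.
\item[\rm(ii)] If $g\in P$ moves isotypic components of $T_R$ of total dimension $b$, then $\cd(g)\ge(1-1/p)b$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a fixed point of $RP$, the sum of the isotypic components in a $P$-orbit is induced from the stabilizer of one of them. The same holds for $\langle g\rangle$.
\end{proof}

\begin{lemma}\label{chain}
Consider a descending chain of steps that starts at a $p$-group $P$ and has weights $w_1,w_2,\dots$
\begin{enumerate}
\item[\rm(i)] At most $\sigma(P)/(p-1)$ of the weights are positive.
\item[\rm(ii)] If $P$ has width at most $k$, then $\sum w_i^{3/4}=O(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Psi(P)=\sum(dm^{3/4}-md^{3/4})$, where $d$ and $m$ run over the dimensions and multiplicities of the constituents of $T_P$. Take one step, and sort the irreducible modules into orbits under twisting by $\alpha$. By Clifford's theory, different orbits restrict to disjoint sets of constituents.

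A constituent fixed by twisting splits into $p$ distinct ones. It contributes $w=md$ to the weight and lowers $\sigma$ by $p-1$. It lowers $\Psi$ by $(p^{1/4}-1)md^{3/4}$.

The members of a free orbit, with multiplicities $m_1,\dots,m_p\ge0$, restrict to the same irreducible module. The orbit contributes $w=pd\min m_j$. It does not raise $\sigma$, and lowers it by at least $p-1$ if $w>0$. It lowers $\Psi$ by
\[
d\Bigl(\sum m_j^{3/4}-\bigl(\sum m_j\bigr)^{3/4}\Bigr)\ge d\,(p-p^{3/4})(\min m_j)^{3/4};
\]
the inequality holds because the left side is nondecreasing in each $m_j$.

This proves (i). In both cases $\Psi$ drops by at least $(2^{1/4}-1)w^{3/4}$, and by subadditivity the same is true for the whole step. Finally, Definition \ref{width} gives $\Psi(P)\le k+sn^{3/4}-(n-k)$, while $\Psi(\{1\})=n^{3/4}-n$. So the total drop is at most $3k$.
\end{proof}

\begin{lemma}\label{glaub}
Let $t$ be an automorphism of a $p$-group $P$ with $t^e=1$, where $e<p$ is prime. Let $V$ be a $P$-module with $V^t\cong V$ and with no nonzero $[P,t]$-invariants. Then $\delta(V|_{C_P(t)})\le2\dim V/e$.
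\end{lemma}

\begin{proof}
The $e$ constituents in a nontrivial $t$-orbit have the same restriction to $C=C_P(t)$. So we may assume that $V$ is irreducible. By Glauberman's theorem \cite[Thm.\,13.6]{Is}, $V$ extends to $P\rtimes\langle t\rangle$ in such a way that the trace of $gt^j$ is $\epsilon\beta(g)$ for $g\in C$ and $t^j\ne1$. Here $\epsilon=\pm1$ and $\beta$ is an irreducible character of $C$. Hence $C$ has the same character $\psi$ on the eigenspaces of the $e-1$ nontrivial eigenvalues of $t$, and the character $\psi+\epsilon\beta$ on the remaining one. We have $\psi\ne0$, since $[P,t]$ acts nontrivially.

If $\epsilon=-1$, then $\delta\le\psi(1)\le\dim V/(e-1)$. If $\epsilon=1$, then $\beta(1)$ is a power of $p$ smaller than $\dim V$, so $\delta\le(1/e+1/p)\dim V$.
\end{proof}

\section{The bound up to an exponential factor}

In this section $\Gamma$ is a group of width at most $k$ that is normal in a group $\Gamma^+\subset\Aut(X)$, and $A$ is maximal among the abelian subgroups of $\Gamma$ normal in $\Gamma^+$.

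\subsection{A normal series}\label{series}

Put $N=F(C_\Gamma(A))$. Every characteristic abelian subgroup of $N$ lies in $A$, so $A$ is the center of $N$. The class of $N$ is at most $2$, for otherwise the last noncentral term of its lower central series would be abelian. For every Sylow subgroup $N_q$, the group $[N_q,N_q]$ has exponent at most $q$: if the exponent were $q^b$ with $b\ge2$, the $q^{b-1}$th powers would generate a noncentral abelian subgroup.

Let $\Omega_q$ be the set of constituents of $T_{N_q}$. For $W\in\Omega_q$, let $N_W$ be the image of $N_q$ in $\GL(W)$ and let $M_W$ be its quotient by the center. Then $M_W$ is a symplectic ${\bf F}_q$-space of order $(\dim W)^2$, and the character of $W$ vanishes off the center. Call $W$ \emph{ordinary} if $\dim W=q\ge5$, and \emph{exceptional} if it is neither ordinary nor one-dimensional. Define a normal series
\[
\Gamma\supseteq\Gamma_0\supseteq\Gamma_1\supseteq\Gamma_2\supseteq\Gamma_3\supseteq N\supseteq A
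\]
as follows.
\begin{itemize}
\item $\Gamma_0$ is the kernel of the action on the set of components of $\Gamma$.
\item $\Gamma_1$ is the kernel of the action of $\Gamma_0$ on all the sets $\Omega_q$. It centralizes $A$ and acts symplectically on every $M_W$, and $F(\Gamma_1)=N$.
\item $\Gamma_2$ consists of the elements of $\Gamma_1$ that induce inner automorphisms of all components and act trivially on $M_W$ for all exceptional $W$.
\item For ordinary $W\in\Omega_q$, let $U_W$ be generated by the $q$-elements of the image of $\Gamma_2$ in $\SL(M_W)=\SL_2(q)$. It is trivial, of order $q$, or all of $\SL_2(q)$. The group $\Gamma_3$ consists of the elements of $\Gamma_2$ that map into every $U_W$.
\end{itemize}

\begin{lemma}\label{fit}
Let $Z$ be a normal subgroup of $\Gamma_1$ that centralizes $E(\Gamma)$ and acts as a $q$-group on $M_W$ for all $q$ and all $W\in\Omega_q$. Then $Z\subseteq N$.
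\end{lemma}

\begin{proof}
The quotient $N_q/(A\cap N_q)$ embeds in $\bigoplus M_W$, so $Z$ acts on $N_q$ as a $q$-group. Also $C_Z(N)$ centralizes $F^*(\Gamma_1)$, so it lies in the central subgroup $A$. Hence $Z$ is nilpotent.
\end{proof}

Call the layers $\Gamma_0/\Gamma_1$, $\Gamma_2/\Gamma_3$ and $N/A$ \emph{regular}. For a $p$-subgroup $P$ of $\Gamma$, let $\rho(P)$ be the sum of $\log_p[P\cap U:P\cap U']$ over the regular layers $U/U'$. Let $\beta_p$ be $p-1$ times the number of composition factors of order $p$ in these layers.

\begin{lemma}\label{regular}
We have $(p-1)\rho(P)\le\sigma(P)\le2k$; in particular, $\beta_p\le2k$. For $p=2$ this remains true if $\Gamma_2/\Gamma_3$ is replaced by the image of $\Gamma_2$ in $\prod\SL(M_W)$.
\end{lemma}

\begin{proof}
Let $U/U'$ be one of these layers, and let $P\subseteq U$ be a $p$-group not contained in $U'$. By Lemma \ref{chain}(i), it suffices to find a step $P\supset P'$ of positive weight with $P'\supseteq P\cap U'$.

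For $\Gamma_0/\Gamma_1$, use Lemma \ref{move}(i). For $N/A$, the group $P$ has a nontrivial image in some $M_W$, and $W$ is invariant under twisting by all characters of $M_W$.

In the remaining cases there is an ordinary $W\in\Omega_q$, $q\ne p$, such that $P$ has a nontrivial image $\bar P$ in $\SL_2(q)$ and $P\cap U'$ has trivial image. The group $\bar P$ acts freely on $M_W\setminus\{0\}$. It is cyclic or generalized quaternion, so its Schur multiplier is trivial. Thus the action of $P$ on ${\rm End}\,W$ comes from a representation of $\bar P$ on $W$, and at a fixed point of $N_qP$ the $W$-isotypic component is a tensor product of $P$-modules with one factor $W$.

The space ${\rm End}\,W$ is a sum of lines indexed by $M_W$. So it is the trivial $\bar P$-module plus a multiple of the regular one. In particular, it contains every linear character $\alpha$ of $\bar P$, so two constituents of $W$ (possibly equal) differ by the twist by $\alpha$. This settles the case $p=2$. If $p$ is odd, $\bar P$ is cyclic of order $h<q$. The multiplicities $m_j$ of its characters in $W$ satisfy $\sum(m_j-q/h)^2=1-1/h$, so all of them are positive.
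\end{proof}

\subsection{Nonabelian composition factors}

Let $\mu(S)$ be the least degree of a faithful permutation representation of a nonabelian simple group $S$. We use the following known facts.
\begin{enumerate}
\item[(S1)] $\Out(S)$ is solvable, of order $O(\log|S|)$. If $S$ is not alternating, then $\log|S|=O(\log^2\mu(S))$. See \cite[Chap.\,5]{KL}.
\item[(S2)] $S$ has a nontrivial cyclic Sylow subgroup \cite{KLST}.
\item[(S3)] For a subgroup of $\Sym_j$, the product of the orders of the abelian composition factors is at most $3^j$ \cite[Sect.\,6]{GMP}, and the sum of $\mu(S)$ over the nonabelian ones is at most $2j$.
\end{enumerate}
For the last assertion, the quotient by the solvable radical embeds in $\Sym_j$ by \cite{KP}. The factors of its socle contribute at most $j$ by \cite{EP}. The others come from a subgroup of $\Sym_{\lfloor j/5\rfloor}$, and induction applies.

\begin{lemma}\label{simple}
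There is an absolute constant $\eta\in(0,1/20]$ with the following property. Put $f(\Alt_m)=m$, and $f(S)=\mu(S)^\eta$ for the other nonabelian simple groups. Then the sum of $f(S)$ over the nonabelian composition factors of $\Gamma$ is $O(k)$.
\end{lemma}

\begin{proof}
Let $R$ be the solvable radical of $\Gamma$. By (S1) and (S3), it suffices to sum over the simple factors of the socle of $\Gamma/R$. In each of them choose an element $u_i$ of odd prime order and a $2$-element $v_i$ inverting it; such pairs exist by the Baer--Suzuki theorem. In a factor $\Alt_m$ choose $\lfloor m/5\rfloor$ pairs with disjoint supports.

Let $P$ be a Sylow $2$-subgroup of a lift of $\prod\langle u_i,v_i\rangle$. The odd Sylow subgroups of this lift are normal. Hence $u_i$ has a preimage $\tilde u_i$ of prime power order on which $P$ acts by a character $\alpha_i\colon P\to\{\pm1\}$, and these characters are independent. Intersect their kernels one after another. The $i$th step has weight at least $\cd(\tilde u_i)\ge1$, because the nontrivial eigenspaces of $\tilde u_i$ are interchanged in pairs. By Lemma \ref{chain}(ii),
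\[
\sum\cd(\tilde u_i)^{3/4}=O(k).
\]
It remains to choose $u$ in a large non-alternating factor $S$ so that $\cd(\tilde u)$ is at least a fixed positive power of $\mu(S)$, for every preimage $\tilde u$ of prime power order.

Suppose first that $S$ is not the image of a component. Then its preimage $S^*$ in $\Gamma$ centralizes $E(\Gamma)$. If the kernel of $S^*$ on some $\Omega_q$ lies in $R$, use that $S$ is generated by at most $\log_2|S|$ conjugates of $u$. By (S3), $\tilde u$ moves at least $\mu(S)/(2\log_2|S|)$ elements of $\Omega_q$, and Lemma \ref{move}(ii) applies.

Otherwise $S^*\cap\Gamma_1$ maps onto $S$. By Lemma \ref{fit}, its kernel on some $M_W$, $W\in\Omega_q$, lies in $R$, so $\mu(S)\le2(\dim W)^2$. If $\tilde u$ moves $W$, then $\cd(\tilde u)\ge\dim W$. If not, it acts nontrivially on $M_W$, as $[\tilde u,S^*\cap\Gamma_1]$ maps onto $S$. Then some commutator $[\tilde u,y]$ with $y\in N_q$ has trace zero on $W$. At a fixed point of $N_q\langle\tilde u\rangle$ we get $2\,\cd(\tilde u)\ge\cd([\tilde u,y])\ge\frac12\dim W$.

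Now let $S$ be the image of a component $\tilde S$. Being large, $S$ is of Lie type, say of rank $l$ over ${\bf F}_q$, its Schur multiplier has order prime to $q$, and $\mu(S)\le q^{O(l)}$ \cite[Chap.\,5]{KL}.

If $l$ is large, $\tilde S$ contains a central quotient of $\SL_{b+1}(q)$ with $b\ge l/3$. Take the unipotent radical $V={\bf F}_q^b$ of a parabolic subgroup of the latter, and take for $u$ the matrix of a $3$-cycle in $\SL_b(q)$. If $l$ is bounded, $\tilde S$ contains a central quotient of $\SL_2(q)$ or is a Suzuki group. Take for $V$ a root subgroup of $\SL_2(q)$, respectively the center of a Sylow $2$-subgroup, and take $u$ in the split torus normalizing $V$. In all cases the orbits of the normalizer of $V$ on its nontrivial characters have at least $(|V|-1)/2$ elements. So $\tilde u$ moves at least that many constituents of $T_V$, and Lemma \ref{move}(ii) applies.

The last choice of $u$ is impossible only when $q$ is a Fermat prime. In that case take $u\in V$. Then $\tilde u=uz$, where $z$ is a $q$-element centralizing $\tilde S$. The torus normalizes $\langle u,z\rangle$, and this gives $\tilde u$ at least $(q-1)/2$ distinct eigenvalues.
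\end{proof}

\begin{corollary}\label{small}
Let $x\ge2$.
\begin{enumerate}
\item[\rm(i)] Omit from the composition factors of $\Gamma/A$ the alternating ones and the abelian ones in regular layers. The logarithms of the orders of the others have sum $O(k)$.
\item[\rm(ii)] For the composition factors of $\Gamma_1/\Gamma_2$ whose order has a prime divisor greater than $x$, the corresponding sum is $O(kx^{-1/10})$.
\item[\rm(iii)] For a prime $q>x$, the group $\Gamma/A$ has $O(kx^{-1/10})$ composition factors of order $q$.
\end{enumerate}
\end{corollary}

\begin{proof}
Lemma \ref{simple} and (S1) handle the non-alternating simple factors. There are $O(k)$ components, so (S3) handles the abelian factors of $\Gamma/\Gamma_0$, and $O(k/q)$ of these have order $q$.

The group $\Gamma_1/\Gamma_2$ is a subdirect product of subgroups of the groups $\Out(S)$ and $\GL(M_W)$, with $W$ exceptional. By (S1) and Lemma \ref{simple}, $\sum\log|\Out(S)|=O(k)$. If $|\Out(S)|$ has a prime divisor greater than $x$, then $x=O(\log^2\mu(S))$. So over all such composition factors $S$ of $\Gamma$,
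\begin{equation}\label{out}
\sum\log|\Out(S)|=O(kx^{-2}).
\end{equation}
Since $\delta(N_q)\le k$, the sum of $(\dim W)^{1/4}$ over the exceptional $W$ is at most $k(2+\sum_q q^{-3/2})=O(k)$. Also $\log|\GL(M_W)|=O(\log^2\dim W)$, and the prime divisors of $|\GL(M_W)|$ are at most $(\dim W)^2$. This gives (ii), and (i) for this layer.

By Lemma \ref{fit}, the kernel of $\Gamma_3$ on the spaces $M_W$ with $U_W=\SL_2(q)$ is $NE(\Gamma)$. Hence the abelian composition factors of $\Gamma_3/N$ have order $2$, and there are $O(k)$ of them by Lemma \ref{regular}. This proves (i). Together with $\beta_q\le2k$, these estimates give (iii).
\end{proof}

\subsection{Commuting subgroups}

Call distinct primes $p,q>x$ \emph{$x$-independent} if each has multiplicative order greater than $x^{0.95}$ modulo the other, $q^4\nmid p^{q-1}-1$ and $p^4\nmid q^{p-1}-1$. For such primes the order formula for $\GL_b(p)$ shows that
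\begin{equation}\label{indep}
\text{the exponent of $q$ in $|\GL_b(p)|$ is at most }4bx^{-0.95}.
\end{equation}

\begin{lemma}\label{primes}
For fixed $\omega$, all but $O(x^{1.96})$ pairs of primes in $(x,\omega x]$ are $x$-independent. For all but $O(x^{0.9})$ primes $p\le2x$, the number $p-1$ has a prime divisor greater than $\log^2x$.
\end{lemma}

\begin{proof}
These are standard counts. Fix $q$. As $q-1$ has $x^{o(1)}$ divisors, $O(x^{0.96})$ residues modulo $q$ have order at most $x^{0.95}$. Products of three of our primes are less than $q^4$, and $y^{q-1}\equiv1\bmod q^4$ has $q-1$ solutions, so $O(x^{1/3})$ of our primes satisfy this congruence. Finally, the number of integers up to $2x$ with no prime divisor above $\log^2x$ is at most $(2x)^{3/4}\prod_{\ell\le\log^2x}(1-\ell^{-3/4})^{-1}=x^{3/4+o(1)}$.
\end{proof}

Let $D(x)$ be the sum of $\max(m-2x-2,0)$ over the composition factors $\Alt_m$ of $\Gamma$.

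\begin{lemma}\label{section}
Let $x$ be large. Let $\pi$ be a set of at most four pairwise $x$-independent primes, at least two of which are at most $2x$. Let $p\in\pi$, $p\le2x$, and let $e$ be an odd prime dividing $p-1$. Then $\Gamma$ has a subgroup
\[
(P\rtimes\langle t\rangle)\times\prod_{q\in\pi\setminus\{p\}}P_q ,
\]
where $P$ is a $p$-group, $P_q$ is a $q$-group, $t$ is an $e$-element and $t^e$ centralizes $P$, such that, with $P_p=C_P(t)$:
\begin{enumerate}
\item[\rm(i)] $\rho(P_q)\ge\beta_q/(q-1)-O(kx^{-1-\eta})$ for every $q\in\pi$;
\item[\rm(ii)] the distinct constituents of $T_P$ that are nontrivial on $[P,t]$ have total dimension at least $D(x)-O(kx^{-\eta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\hat\Gamma$ be the quotient of $\Gamma/A$ by its largest normal $\pi'$-subgroup. For $q\in\pi$, let $O_q$ be its largest normal $q$-subgroup and let $V_q$ be the sum of the chief factors of $\hat\Gamma$ in $O_q$. By Corollary \ref{small}(iii), $\dim V_q=O(kx^{-1/10})$. By Lemma \ref{simple}, $\hat\Gamma$ has $O(kx^{-\eta})$ components. The group $\hat\Gamma/F^*(\hat\Gamma)$ is a subdirect product of its images in the groups $\GL(V_q)$ and $\Out(E(\hat\Gamma))$.

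A completely reducible subgroup of $\GL_b(q)$ has at most $3b/(2q-2)$ composition factors of order $q$ \cite[Thm.\,1]{GGLV}. This, \eqref{out} and \eqref{indep} show that $\hat\Gamma/F^*(\hat\Gamma)$ has $O(kx^{-1-\eta})$ composition factors of order $q$, for each $q\in\pi$.

A factor $\Alt_m$ with $m\ge2x+2$ of the image in $\GL(V_q)$ contributes at least $m/4x$ to the exponent of some prime of $\pi$ other than $q$. So by \eqref{indep} and (S3), the degrees of all such factors of $\hat\Gamma/F^*(\hat\Gamma)$ have sum $O(kx^{-\eta})$.

The other such factors of $\Gamma$ are simple components of $\hat\Gamma$. We discard those that come from $\Gamma_1/\Gamma_2$, which Corollary \ref{small}(ii) allows. The group $\Gamma_2/NE(\Gamma)$ has no such factors. Thus each remaining one either is the image of a component of $\Gamma$ (the \emph{first kind}) or does not lie in the image of $\Gamma_1$ (the \emph{second kind}).

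\emph{Step 2.} Fix $\lambda\in{\bf F}_p^*$ of order $e$. In each remaining $\Alt_m$ take $\lfloor(m-2)/p\rfloor$ disjoint $p$-cycles and an element of order $e$ raising each of them to the power $\lambda$. If $b$ is the total number of these cycles, then $(p-2)b\ge D(x)-O(kx^{-\eta})$.

The factors of the first kind give a subgroup $B_1\rtimes\langle t_1\rangle$ of $E(\Gamma)$, with $B_1$ elementary abelian. Those of the second kind give a subgroup $\bar B_2\rtimes\langle\bar t_2\rangle$ of $\hat\Gamma$. Inside the centralizer of the components of the first kind, take a lift of $(\bar B_2\rtimes\langle\bar t_2\rangle)\times\prod O_q$. By minimality it has the form $(P'\rtimes\langle t_2\rangle)\times\prod_{q\ne p}P_q$, and $t_2^e$ centralizes $P'$. Put $P=B_1\times P'$ and $t=t_1t_2$.

Every $P_q$, including $P_p$, maps onto $O_q$. Since the kernel of $\Gamma/A\to\hat\Gamma$ is a $\pi'$-group, $\rho(P_q)$ counts all composition factors of order $q$ in regular layers except those of $\hat\Gamma/O_q$. So Step 1 gives (i).

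\emph{Step 3.} Let $B_2$ be a minimal $t$-stable subgroup of $P'$ mapping onto $\bar B_2$, and put $B=B_1\times B_2$. Then $B\subseteq[P,t]$, and the Frattini subgroup of $B$ lies in $A$. The characters of $B$ of order dividing $p$ form an ${\bf F}_p$-space $B^*$ of dimension $b$, on which $t$ acts by a scalar of order $e$. Call $\alpha\in B^*$ \emph{useful} if, for some irreducible $B$-module $W$, the module $W\otimes\alpha^j$ occurs in $T_B$ for at least $p-1$ values of $j\in{\bf F}_p$. We claim that useful characters span $B^*$.

The coordinate characters of $B_1$ are useful, since the normalizer of $B$ can raise one of its $p$-cycles to any power while centralizing the others and $B_2$. Now let $g\in B_2$ have a nontrivial image in $\bar B_2$. Then $g\notin\Gamma_1$, so $g$ moves an element of some $\Omega_q$ or a component of $\Gamma$.

In the first case put $R=N_q$. In the second case the component is a $\pi'$-group, since $g$ normalizes every component of $\hat\Gamma$. Let $R$ be a $B$-stable Sylow subgroup of the product of the components in its $B$-orbit, for a prime given by (S2). Then $R$ is abelian and $g$ acts on it nontrivially. In both cases $g$ moves a constituent of $T_R$ that is fixed by $B_1$ and $A$. By Lemma \ref{move}(i), some useful character is trivial on $B_1$ but not on $g$. This proves the claim.

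\emph{Step 4.} Divide the constituents of $T_B$ into classes under twisting by $B^*$. Choose a basis of useful characters, and assign each to a class that witnesses its usefulness. Let a class have $h$ members of dimension $d$, and let $\Sigma\subseteq B^*$ be their common stabilizer. Put $s=\dim\Sigma$; then $p^s\le d^2$.

The class is a subset of an affine space over $B^*/\Sigma$. Projection along an assigned character that is nonzero in this quotient removes at least $p-2$ points. Repeating this, we see that at most $s+(h-1)/(p-2)$ characters are assigned to the class. As $d$ is a power of $p$, we have $(p-2)s+h-1\le dh$ unless $(d,s,h)=(p,2,1)$.

In that exceptional case, let $W$ be the only member. Then ${\rm End}\,W=\bigoplus_{\alpha\in\Sigma}\alpha$, so commutators act on $W$ by scalars and define a nonzero alternating form on the dual of $\Sigma$. The element $t$ multiplies this form by $\lambda^{\pm2}\ne1$, so it moves $W$. The $e$ conjugate classes have the same $\Sigma$. Together they receive at most two characters and have dimension $ep$.

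Summing over the classes, we get $\delta(B)\ge(p-2)b$. Removing the trivial constituent and using $B\subseteq[P,t]$ gives (ii). (The loss of $1$ is harmless, since $x=O(k)$ if $b>0$.)
\end{proof}

\begin{theorem}\label{first}
There is an absolute constant $c_1\ge1$ such that $[\Gamma:A]\le(c_1k)^k$.
\end{theorem}

\begin{proof}
Let $x$ run over $1,2,4,\dots$ Give each prime $p\in(x,2x]$ the mass $(\log p)/(p-1)$. Let $\theta(x)$ be the total mass and let $\beta(x)$ be the corresponding mean of the numbers $\beta_p$. By the theorems of Chebyshev and Mertens, $\theta(x)$ lies between two positive constants and $\sum_{x\le y}\theta(x)=\log y+O(1)$. In particular, $\log m!\le\sum_x\theta(x)\max(m-2x-2,0)+O(m)$. So Lemma \ref{simple} and Corollary \ref{small}(i) give
\begin{equation}\label{sum}
\log[\Gamma:A]\le\sum_x\theta(x)\bigl(\beta(x)+D(x)\bigr)+O(k).
\end{equation}
The terms vanish unless $x=O(k)$. It therefore suffices to prove that
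\begin{equation}\label{range}
\beta(x)+D(x)\le k+O\bigl(k/\log^2(2x)\bigr),
\end{equation}
and we may assume that $x$ is large.

Let $p,q\in(x,2x]$ be $x$-independent, and let $e>\log^2x$ be a prime dividing $p-1$. Apply Lemma \ref{section} with $\pi=\{p,q\}$. Let $U$ be the sum of the distinct constituents of the tangent module of $P\langle t\rangle\times P_q$ given by Definition \ref{width}. Then $\dim U\le k$. Write $U=U_1\oplus U_2$, where $U_1$ is the space of $[P,t]$-invariants. We have $\dim U_2\ge D(x)-O(kx^{-\eta})$, and $\delta(U_2|_{P_p\times P_q})\le2k/e$ by Lemma \ref{glaub}. Now Lemma \ref{regular} and \eqref{pair} yield
\[
\beta_p+\beta_q\le\sigma(P_p)+\sigma(P_q)+O(kx^{-\eta})\le2\bigl(k-D(x)\bigr)+O(k/\log^2x).
\]
By Lemma \ref{primes}, the remaining pairs form a proportion $O(x^{-0.03})$. For them we use $\beta_p\le2k$ and $D(x)=O(k)$. Averaging gives \eqref{range}.
\end{proof}

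\section{The optimal bound}

From now on $n$ is large, and $G\subset\Aut(X)$ has no abelian normal subgroup of index at most $n!$. Until Subsection \ref{end}, the notation of Section 2 refers to $\Gamma=\Gamma^+=G$ and $k=n$.

\subsection{Large alternating factors}

\begin{lemma}\label{large}
For every $\varepsilon>0$ there is $\kappa>0$ such that, for large $n$, the degrees of the composition factors $\Alt_m$ of $G$ with $m\ge\kappa n$ have sum at least $(1-\varepsilon)n$.
\end{lemma}

\begin{proof}
Since $[G:A]>n!$, inequalities \eqref{sum} and \eqref{range} give
\begin{equation}\label{deficit}
\sum_{x\le n}\max\bigl(n-\beta(x)-D(x),0\bigr)=O(n).
\end{equation}
So for some $\kappa$ depending only on $\varepsilon$, there is a power of two $y\in[\kappa n,n]$ with $\beta(y)+D(y)\ge(1-\varepsilon/2)n$. We are done if $\beta(y)\le\varepsilon n/2$, so assume the contrary. Then $\beta_\ell>0$ for a positive proportion of the primes $\ell\in(y,2y]$. By \eqref{deficit} again, there is a power of two $x\le y/2$, with $n/x$ bounded in terms of $\varepsilon$, such that
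\begin{equation}\label{full}
\beta(x)+D(x)\ge n-y/4 .
\end{equation}

By Lemma \ref{primes}, we can choose $\ell$ with $\beta_\ell>0$ so that Lemma \ref{section} applies, with $e>\log^2x$, to $\pi=\{p,q,r,\ell\}$ for all but a proportion $o(1)$ of the triples of primes $p,q,r\in(x,2x]$. Take such a triple and put $n'=n-D(x)$. We claim that
\begin{align}
\delta(P_p)&\le n'-y+o(n),\label{one}\\
\delta(P_r)+\nu(P_p)+\nu(P_q)&\le n'+o(n).\label{two}
\end{align}

To prove \eqref{one}, we show that some constituent of $T_P$ has multiplicity greater than $y$. As $\rho(P_\ell)>0$, there is $a\in P_\ell$ that represents a nontrivial element of a regular layer.

If the layer is $\Gamma_0/\Gamma_1$, then $a$ moves some $W\in\Omega_s$. Since $\ell p>n$, the group $P$ fixes $W$. At a fixed point of the admissible group $N_s\langle a\rangle P$, the element $a$ identifies at least $\ell$ isotypic components as $P$-modules.

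In the other two cases there is $W\in\Omega_s$ of dimension $s>y$ such that $a$ gives a noncentral semisimple element of $\SL(M_W)$ or a nonzero vector of $M_W$. Again $P$ fixes $W$. The centralizer of that element, or the stabilizer of that vector, has order divisible by $\ell$ and less than $\ell p$. So $P$ acts trivially on $M_W$. As $p\ne s$, it centralizes $N_W$. Hence the $W$-isotypic component at a fixed point of $N_sP$ is a sum of $s$ isomorphic $P$-modules.

Thus $\delta(P)\le n-y+1$. By Lemmas \ref{section}(ii) and \ref{glaub}, $\delta(P_p)\le\delta(P)-D(x)+o(n)$. This is \eqref{one}.

To prove \eqref{two}, let $U$ be the sum of the distinct constituents of $T_{P_r}$. On a nontrivial irreducible $P_r$-module some element acts as a scalar of order $r$. So, on average, the fixed space of an element is at most the fraction $1/r$ of that module. Applying this to $U\otimes U^*$, we find $g\in P_r$ such that the squares of the multiplicities of its eigenvalues on $U$ have sum at most $n+n^2/r=O(n)$.

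Take a fixed point of the admissible group $P\langle t\rangle\times\langle g\rangle\times P_q$. Let $Z$ be the sum of the eigenspaces of $g$ of dimension less than $e$ in the tangent space. At most $n/e$ eigenvalues are omitted, so the Cauchy--Schwarz inequality gives $\dim Z\ge\delta(P_r)-o(n)$.

An irreducible $P\langle t\rangle\times P_q$-module of dimension greater than $1$ has dimension at least $e$, so it does not occur in $Z$. Among these modules, the constituents that are nontrivial on $[P,t]$ have total dimension at least $D(x)-o(n)$. They contribute $O(n/e)$ to $\nu(P_p)$ and to $\nu(P_q)$, by Lemma \ref{glaub}. Every other constituent is a tensor product of irreducible modules of $P_p$ and $P_q$, one of which is linear since $pq>n$. Hence $n-\dim Z\ge D(x)+\nu(P_p)+\nu(P_q)-o(n)$, which is \eqref{two}.

Add \eqref{two}, its analogue with $q$ and $r$ interchanged, and twice \eqref{one}. This gives
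\[
2\sigma(P_p)+\sigma(P_q)+\sigma(P_r)\le4n'-2y+o(n).
\]
By Lemmas \ref{regular} and \ref{section}(i), the same bound holds for $2\beta_p+\beta_q+\beta_r$. Averaging over the triples, we get $\beta(x)\le n'-y/2+o(n)$, contrary to \eqref{full}.
\end{proof}

\subsection{Fixed points of alternating groups}

\begin{lemma}\label{alt}
Fix $\kappa>0$, let $n$ be large and let $m\ge\kappa n$. Then $\Aut(X)$ does not contain the double cover $2.\Alt_m$. If it contains $\Lambda=\Alt_m$, then:
\begin{enumerate}
\item[\rm(i)] $\chi(X^\Lambda)=1$. At every point of $X^\Lambda$, the tangent module is the sum of a trivial module and $u$ copies of the standard $(m-1)$-dimensional one, where $2u$ is the value of $\cd$ on a $3$-cycle.
\item[\rm(ii)] If $m$ is odd and $z$ is an $m$-cycle, then $X^z=X^\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double cover contains a central product of $\lfloor m/4\rfloor$ quaternion groups, which has no faithful module of dimension $n$. The only irreducible $\Lambda$-modules of dimension at most $n$ are the trivial and the standard one \cite{Ra}. This gives the description of the tangent module.

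For a subgroup $P\subset\Lambda$ of prime power order, let $Y(P)$ be the group of even permutations that preserve every orbit of $P$. The two groups have the same invariants in the standard module, and $X^P$ is connected. Therefore
\begin{equation}\label{young}
X^\Lambda\ne\varnothing\ \Longrightarrow\ X^P=X^{Y(P)}.
\end{equation}

Write $m=2^am_0$ with $m_0$ odd, and divide the letters into $m_0$ blocks of size $2^a$. Let $P_0$ be the even part of a product of Sylow $2$-subgroups of the symmetric groups of the blocks. Let $z$, of order $m_0$, normalize $P_0$ and permute the blocks cyclically. Alternating groups on a connected family of sets of size at least $3$ generate the alternating group on the union. It follows that $\Lambda$ is generated by $Y(P_0)$ and the alternating groups on the cycles of the elements of prime power order in $\langle z\rangle$. So if $X^\Lambda\ne\varnothing$, then $X^\Lambda=X^{P_0\langle z\rangle}$ by \eqref{young}. With Lemma \ref{smith}, this gives (i) and (ii). It remains to find a fixed point.

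\emph{Let $m\equiv0,1\bmod4$.} There are involutions $g_1,g_2\in\Lambda$ whose transpositions together form a circuit or a path through all letters. The characters of the elementary abelian group $Y_i=Y(\langle g_i\rangle)$ correspond to sets of transpositions of $g_i$, up to complement. The normalizer of $Y_i$ permutes these transpositions arbitrarily. So only the empty set and singletons occur in $T_{Y_i}$, as all other orbits have more than $n$ elements. Singletons are nontrivial on $g_i$, whence $X^{g_i}=X^{Y_i}$. The dihedral group $\langle g_1,g_2\rangle$ is admissible, and its fixed points are fixed by $\langle Y_1,Y_2\rangle=\Lambda$.

\emph{Let $m\equiv2,3\bmod4$.} By the previous case, \eqref{young} applies to the subgroups $\Alt_{m-2}$. Let $g$ be a product of disjoint cycles $g_i$ of the same odd prime power length $l\le m/2$, and let $P$ be generated by the $g_i$. Then $X^P$ is fixed by the alternating groups on all these cycles. No constituent of $T_P$ is nontrivial on two of the $g_i$. For $2l\le m-2$ this is seen in the standard module of $\Alt_{m-2}$. Otherwise such a constituent would give a submodule of dimension at least $(l-1)^2>n$ in the tangent space. Hence $X^g=X^P$.

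So it suffices to find an admissible subgroup that generates $\Lambda$ together with the alternating groups on the cycles of its elements $g$ of this form. The group $P_0\langle z\rangle$ does so unless $m$ is a prime power. If $m$ is a proper prime power, take a regular elementary abelian subgroup. If $m$ is prime, take ${\bf Z}/m\rtimes{\bf Z}/l$ for an odd prime $l$ dividing $(m-1)/2$.
\end{proof}

\subsection{From factors to subgroups}

Fix $\varepsilon=1/(100c_1)$ and take $\kappa$ from Lemma \ref{large}. Let $\Alt_{m_i}$ be the composition factors of $G$ with $m_i\ge\kappa n$. Their number is bounded, by Lemma \ref{simple}. Let $K$ be the largest normal subgroup of $G$ with no such factor. The socle of $G/K$ is a product of such factors, and its index is bounded, so it is $\prod\Alt_{m_i}$.

Let $G_i$ be the preimage of the $i$th factor, and let $L_i$ be the smallest normal subgroup of $G_i$ mapping onto that factor. The group $L_i$ is perfect, and
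\begin{equation}\label{dich}
\text{a normal subgroup of $G_i$ either contains $L_i$ or lies in $K$.}
\end{equation}

Put $x=n/\log n$. By Lemma \ref{primes}, there are primes $p\in(x,2x]$ and $e>\log^2x$ with $e\mid p-1$. Call $i$ \emph{standard} if some $p$-element $a\in G_i$ mapping to a $p$-cycle satisfies $\cd(a)<2(p-1)$.

\begin{lemma}\label{standard}
The sum of the $m_i$ over the standard $i$ is at least $(1-3\varepsilon)n$.
\end{lemma}

\begin{proof}
Each $\Alt_{m_i}$ contains a product of $\lfloor(m_i-2)/p\rfloor$ groups ${\bf F}_p\rtimes{\bf F}_p^*$, with two spare letters used to correct signs. A lift of the product of all these groups has a normal Sylow $p$-subgroup $B$. A complement acts on $B$ through $\mathcal T=\prod{\bf F}_p^*$. Each of the $p$-cycles has a preimage $a\in B$ such that $\mathcal T$ acts on $\langle a\rangle$ through the corresponding factor ${\bf F}_p^*$. In particular, $\cd(a)\ge p-1$.

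Suppose that a constituent $W$ of $T_B$ is nontrivial on two such elements $a,a'$. It is not linear, for then it would have $(p-1)^2>n$ conjugates. So $\dim W=p$, and its stabilizer in $\mathcal T$ has index at most $\log n<e$. Hence $a$ has at least $(p-1)/\log n$ distinct eigenvalues on $W$. But the stabilizer contains an element of order $e$ that centralizes $a$ and not $a'$. By Lemma \ref{glaub}, $a$ has at most $2p/e$ eigenvalues on $W$, a contradiction.

Thus $\sum\cd(a)\le n$. So the sum of the $m_i$, with the nonstandard ones counted twice, is at most $n+o(n)$. Now use Lemma \ref{large}.
\end{proof}

\begin{lemma}\label{split}
Let $i$ be standard, $m=m_i$ and $\Theta_i=[N,L_i]$.
\begin{enumerate}
\item[\rm(i)] $\Theta_i$ is abelian and $L_i/\Theta_i\cong\Alt_m$. If $m>n$, then $\Theta_i$ is trivial.
\item[\rm(ii)] The extension splits over $\Alt_{m-1}$, and all splittings are conjugate under $\Theta_i$.
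\item[\rm(iii)] An element of $G$ centralizing $G_i/K$ centralizes $\Theta_i$ and $L_i/\Theta_i$. For distinct standard $i$, the groups $L_i$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ as in the definition. We first show that $a$ normalizes every component. Otherwise, by Lemma \ref{simple}, it has an orbit of $p$ components $S_j$ of order prime to $p$. By (S2), their product has a nontrivial abelian $a$-stable Sylow subgroup $R$. Put $R_j=R\cap S_j$ and $R_j'=[R_j,N_{S_j}(R_j)]$. By Burnside's transfer theorem, $R_j'\ne1$. A constituent of $T_R$ that is nontrivial on exactly $b\ge1$ of the groups $R_j'$ has at least $2^b\ge2b$ conjugates with the same support. So $b<p$, all these characters are moved by $a$, and there are at least $2p$ of them. This contradicts Lemma \ref{move}(ii).

By the same lemma, $a$ acts on each $\Omega_q$ either trivially or as a single $p$-cycle on linear characters. The normal closure of $a$ in $G_i$ contains $L_i$. Its image in $\Sym(\Omega_q)$, if nontrivial, is generated by conjugate $p$-cycles, so it is a direct product of isomorphic primitive groups acting on disjoint sets.

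Suppose that $L_i$ acts nontrivially on $\Omega_q$. By \eqref{dich}, this image has exactly one composition factor $\Alt_m$, so it has only one nontrivial orbit $\Delta_q$. By Jordan's theorem \cite[Thm.\,13.9]{Wi}, a primitive group of degree at least $p+3$ containing a $p$-cycle contains the alternating group. Hence $|\Delta_q|=m$ and the image is $\Alt_m$.

The groups $\GL(M_W)$ are too small to involve $\Alt_m$. By \eqref{dich}, $L_i$ acts trivially on all $M_W$. Being perfect, it centralizes $N_W$ for every $W$ outside the sets $\Delta_q$.

If a component maps onto the $i$th factor, then it equals $L_i$. In that case $\Theta_i=1$, and (i), (ii) follow from Lemma \ref{alt}. Otherwise, by (S1), $L_i$ acts on $E(G)$ through a product of simple quotients of components lying in $K$. So it centralizes $E(G)$ by \eqref{dich}. Lemma \ref{fit} now gives $L_i\cap\Gamma_1\subseteq N$. Hence at least one set $\Delta_q$ is present, $m\le n$, and $L_i/(L_i\cap N)\cong\Alt_m$. The group $L_i/\Theta_i$ is a perfect central extension of $\Alt_m$.

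The characters in $\Delta_q$ embed the $q$-part of $\Theta_i$ in $({\bf C}^*)^m$. The image is $[V,\Alt_m]$, where $V$ is the image of $N_q$. Let $\zeta$ be a ratio of two coordinates of an element of $V$. Taking commutators with two $3$-cycles that share one letter produces $(\zeta,\zeta^{-1},1,\dots,1)$. It follows that, for some $h$, $\Theta_i$ is the module of vectors with zero sum in $({\bf Z}/h)^m$. Its restriction to $\Alt_{m-1}$ is induced from the trivial $\Alt_{m-2}$-module ${\bf Z}/h$.

Shapiro's lemma gives $H^2(2.\Alt_{m-1},\Theta_i)=0$ and $H^1(\Alt_{m-1},\Theta_i)=0$. So the natural homomorphism $2.\Alt_{m-1}\to L_i/\Theta_i$ lifts to $L_i$. By Lemma \ref{alt} the lift kills the center. This proves (i) and (ii).

An element centralizing $G_i/K$ commutes with $\Alt_m$ on each $\Delta_q$, so it fixes $\Delta_q$ pointwise and centralizes $\Theta_i$. In particular, distinct standard $i,j$ have disjoint sets $\Delta_q$. Therefore $[L_i,L_j]\subseteq\Theta_i\cap\Theta_j=1$.
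\end{proof}

\subsection{The main theorem}\label{end}

\begin{theorem}\label{mainthm}
There is an absolute constant $c$ such that, for every smooth acyclic complex variety $X$ of dimension $n$, every finite subgroup $G$ of $\Aut(X)$ has one of the following properties:
\begin{enumerate}
\item[\rm(a)] $G$ has an abelian normal subgroup of index at most $c\cdot n!$;
\item[\rm(b)] $G$ has a fixed point, and its quotient by the center is $\Alt_{n+1}$ or $\Sym_{n+1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{first} we may assume that $n$ is large and that $G$ is as above. For each standard $i$, choose $\Lambda_i\cong\Alt_{m_i-1}$ in $L_i$ by Lemma \ref{split}(ii). Let $u_i$ be its multiplicity from Lemma \ref{alt}(i).

Take pairwise coprime odd numbers $m_i'<m_i$ with $m_i'=m_i-o(n)$, for instance distinct primes. Take natural subgroups $\Lambda_i'=\Alt_{m_i'}$ of $\Lambda_i$ and $m_i'$-cycles $z_i\in\Lambda_i'$. The group $Z=\prod\langle z_i\rangle$ is cyclic. By Lemma \ref{alt}(ii), its fixed points are fixed by every $\Lambda_i'$. For reasons of dimension, no constituent of the tangent module there is nontrivial on two of these groups. So $\sum u_i(m_i'-1)\le n$.

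Let $I$ be the set of standard $i$ with $u_i=1$. It is stable under conjugation by $G$, and by Lemma \ref{standard},
\[
M:=\sum_{i\in I}m_i\ge(1-7\varepsilon)n .
\]
From now on $i$ runs over $I$. Let $L$, $\Theta$, $\Lambda$ be the products of the groups $L_i$, $\Theta_i$, $\Lambda_i$. Put $\Gamma=C_G(\Lambda)$ and $\Gamma^+=N_G(\Lambda)$. Put $\gamma=4$ if $|I|=1$, and $\gamma=n/\log^2n$ otherwise. We claim that $\Gamma$ has width at most
\[
k=n-M+|I|(\gamma+2)+(|I|-1)n^{3/4}.
\]

Let $H=P\langle t\rangle\times Q\subseteq\Gamma$ be as in Definition \ref{width}. We can choose the numbers $m_i'\ge m_i-\gamma$ prime to the order of $t$; for $|I|>1$ this follows from the prime number theorem with its classical error term. Then $H\times Z$ is admissible: join to $P$ and $Q$ the Sylow subgroups of $Z$ for their primes, and join the rest of $Z$ to $\langle t\rangle$. At a fixed point of this group, the standard module of each $\Lambda_i'$ occurs once, so $H$ acts on it by scalars. Taking the sum of these modules for $T''$ proves the claim.

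By Theorem \ref{first}, $\Gamma$ has an abelian subgroup $A$ of index at most $(c_1k)^k$ that is normal in $\Gamma^+$. Let $G^0$ be the centralizer in $G$ of $\prod G_i/K$. Lemma \ref{split} and the Frattini argument give $G=L\Gamma^+$ and $G^0=\Theta\Gamma$. They also give $[\Gamma,\Theta]=1$ and $[\Gamma,L]\subseteq\Theta$. Hence $\Theta A$ is an abelian normal subgroup of $G$, and
\[
[G:\Theta A]\le|I|!\,\Bigl(\prod m_i!\Bigr)(c_1k)^k .
\]
Note that $k\le8\varepsilon n$, so $c_1k\le M/2$. There are three cases.

\emph{Case $|I|\ge2$.} Here $\prod m_i!\le2^{-\kappa n}M!$ and $M+k=n+O(n/\log^2n)$. So the index is at most $2^{-\kappa n+o(n)}\,n!$, and (a) holds.

\emph{Case $|I|=1$ and $M\le n$.} Put $s=n-M$, so that $k=s+6$. The index is at most
\[
M!\,M^s\,2^{-s}\bigl(c_1(s+6)\bigr)^6=O(n!),
\]
and (a) holds.

\emph{Case $|I|=1$ and $M>n$.} By Lemma \ref{split}(i), $L\cong\Alt_M$. By Lemma \ref{alt}(i), $M=n+1$, the tangent module at each point of $X^L$ is the standard one, and $X^L$ is a finite set of Euler characteristic $1$. So $X^L$ is a single point. It is fixed by $G$, since $L$ is normal. By Schur's lemma $C_G(L)$ acts there by scalars, so it is the center of $G$, and (b) holds.
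\end{proof}

\begin{corollary}\label{affine}
There is $n_0$ such that $J_{\Aut({\bf A}^n)}=(n+1)!$ for all $n\ge n_0$, over every field of characteristic zero.
\end{corollary}

\begin{proof}
A finite group of polynomial automorphisms is defined over a finitely generated subfield, which embeds in ${\bf C}$. So Theorem \ref{mainthm} gives the upper bound when $n+1\ge c$. The standard representation of $\Sym_{n+1}$ gives the lower bound.
\end{proof}

\begin{corollary}
For $n\ge n_0$, the automorphism group of the free associative algebra of rank $n$ over a field of characteristic zero has Jordan constant $(n+1)!$.
\end{corollary}

\begin{proof}
An automorphism that is trivial on the commutative quotient is unipotent modulo every power of the augmentation ideal. If it has finite order, it is the identity. So finite subgroups embed in $\Aut({\bf A}^n)$. Linear substitutions give the lower bound.
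\end{proof}

Our estimates do not reach small dimensions, so the following is left open here.

\begin{question}
Is $J_{\Aut({\bf A}^n_{\bf C})}=J_{\GL_n({\bf C})}$ for every $n$?
\end{question}

\end{document}
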